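\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Var}{\operatorname{Var}}

\title{The Stationary Rotor Walk in the Plane\\ Winds Like a Logarithmic Spiral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We follow one chip driven by clockwise rotors on $\Z^2$ in equilibrium, that is, with the initial rotors forming a uniform spanning tree. Its path has been expected to converge to space-filling SLE$_8$. We prove that it does not. Between distances $r$ and $R$ the chip winds counterclockwise about its starting point through $\ln(R/r)$ radians, with constant error in the mean and fluctuations of order at most $\sqrt{\ln(R/r)}$, so no scaling limit can be mirror symmetric. We also prove that the chip is diffusive. Both results come from an exact law, valid on every plane graph, which equates the expected number of extra turns with an effective resistance in the dual graph.
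\end{abstract}

Place on each vertex of $\Z^2$ a rotor pointing to one of the four neighbors, and place one chip at the origin. At each step the rotor under the chip makes a quarter turn clockwise, and the chip follows it. Cooper and Spencer \cite{CS} showed that when many chips of the same parity are moved in parallel by this rule, their numbers agree to within a constant with the expected numbers for random walk, whichever way the rotors turn. Our subject is the path of a single chip.

That path depends on the initial rotors, and two choices have been studied since the work of Priezzhev, Dhar, Dhar and Krishnamurthy \cite{PDDK}. The first is to set the rotors independently and uniformly. Bou-Rabee and Peres \cite{BP} recently proved that the chip then visits order $t^{2/3}$ vertices in $t$ steps. The second is the equilibrium of the machine. On a finite graph the chip settles into an Eulerian tour, during which the rotors other than its own form a spanning tree directed toward it. So take the uniform spanning tree of $\Z^2$ \cite{P}, point every rotor along the tree toward the origin, and set the rotor at the origin uniformly. This gives the {\em stationary rotor walk}, which was predicted in \cite{PDDK} to be diffusive.

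The stationary walk never repeats a directed edge, and whenever the rotors close a clockwise cycle it fills in the interior \cite{PPS,HLMPPW}. In this it resembles the curve that runs around the uniform spanning tree, which converges to SLE$_8$ by the theorem of Lawler, Schramm and Werner \cite{LSW}. The natural conjecture, which we recall being attributed to Propp (see \cite{CGLL}), is that the rotor walk has the same limit. Our main result is that this is false, because the sense in which the rotors turn remains visible at every scale. {\it Each time its distance from the origin is multiplied by $e$, the chip advances on average one radian counterclockwise.}

The constant has an electrical meaning. On any plane graph, run the chip between two prescribed positions and cancel the edges used in both directions. We show that what remains is the tree path between these positions plus a family of nested counterclockwise cycles, and that the expected number of cycles is exactly an effective resistance in the dual graph. On $\Z^2$ the resistance between radii $r$ and $R$ is about $\frac{1}{2\pi}\ln(R/r)$, and each cycle is worth $2\pi$ radians.

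An expectation alone would say nothing about scaling limits, since it could be carried by rare events. The main step of the proof excludes this by comparing the cycles with the fundamental cycles of a uniform spanning tree. We do not prove that a scaling limit exists.

\section{The Proof}

By rotational symmetry we may let the rotor at the origin point North. Write $X_t$ for the position of the chip after $t$ steps and put $z_0=(\frac12,\frac12)$. Let $\Theta(t)$ be the angle, counted counterclockwise, through which the chip has turned about $z_0$ by time $t$. Let $\tau_r$ be the first time that $|X_t-z_0|\geq r$. Throughout, $K$ and $\gamma$ are positive absolute constants whose values may change.

\begin{theorem}\label{main}
Let $1\leq r\leq R/2$ and $\Delta=\Theta(\tau_R)-\Theta(\tau_r)-\ln(R/r)$.
\begin{enumerate}
\item[(i)] $|\E\Delta|\leq K$ and $\E|\Delta|\leq K\sqrt{\ln(R/r)}$.
\item[(ii)] The probability that $|X_t-z_0|\leq r$ for some $t>\tau_R$ is at most $K/\ln(R/r)$.
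\item[(iii)] For $2\leq\lambda\leq\sqrt t$, with probability at least $1-K/\ln\lambda$,
$$
\sqrt t/\lambda\leq |X_t|\leq\max_{s\leq t}|X_s|\leq\lambda\sqrt t .
$$
\end{enumerate}
\end{theorem}

Call a random unbounded curve $\eta:[0,\infty)\to\R^2$ a {\em scaling limit} if, along some sequence $\delta\to0$ and after any changes of time, the interpolated paths $\delta X$ converge to $\eta$ in law, uniformly on compact intervals.

\begin{corollary}\label{nosle}
No scaling limit has a law invariant under a reflection fixing the origin. In particular, no scaling limit is whole-plane space-filling {\rm SLE}$_\kappa$, for $\kappa=8$ or any other $\kappa$.
\end{corollary}

In the first three subsections $G$ is any finite connected simple plane graph with clockwise rotors. A {\em dart} is an edge with a direction, and a {\em corner} is a sector between consecutive edges at a vertex. We say that the chip occupies the corner just clockwise of its rotor.

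We use the following facts from \cite{PDDK,HLMPPW}. If the rotors other than the chip's form a spanning tree directed toward the chip, then they always will. In $2|E(G)|$ steps the chip uses every dart once and the initial state recurs; this is the {\em tour}. Consequently each corner is occupied once per tour, and the trees seen at any two corners determine each other.

Fix a corner $c_0$, at vertex $v_0$ in face $f_0$, and a corner $c$, at vertex $v$ in face $f\neq f_0$. Draw $f$ as the outer face. Start the chip at $c_0$ with a uniform spanning tree $T$. The tree seen at $c$ is then uniform too.

A {\em flow} is an antisymmetric function on darts, and we regard a walk as a flow. For a function $\psi$ on faces define
$$
\partial\psi(d)=\psi(\text{face to the right of }d)-\psi(\text{face to the left of }d).
$$
These are precisely the divergence-free flows. Let $N$ be the flow of the chip's walk from $c_0$ to $c$, and let $B$ be the path in $T$ from $v_0$ to $v$. Define $h$ by
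\begin{equation}\label{defh}
N-B=\partial h,\qquad h(f_0)=0.
\end{equation}
Send a unit electric current from $f_0$ to $f$ in the dual graph, and let $V(g)$ be the drop in voltage from $f_0$ to the face $g$. The exact law is as follows.

\begin{theorem}\label{exact}
The flow $N-B$ is a sum of nested, edge-disjoint, counterclockwise cycles $L_1,\ldots,L_k$ surrounding $f_0$, and $\E h(g)=V(g)$ for every face $g$. In particular, $\E k$ is the effective resistance between $f_0$ and $f$ in the dual graph.
\end{theorem}

\subsection{The Stack}

Attach a {\em stub} from a point $z_0$ inside $f_0$ to $v_0$ through the corner $c_0$. We treat it as the parent edge of $v_0$, traversed inward at time zero, and we include it in both $N$ and $B$. At each vertex list the edges clockwise, ending with the parent edge, and write $<$ for this order. The chip uses them as exits in this order. Call an edge {\em new}, {\em open} or {\em closed} according as it has been traversed zero, one or two times.

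\begin{claim}\label{stack}
Throughout the tour the open edges, in the order and direction of their traversal, form a trail from $z_0$ to the chip. Each step either appends a new edge to this trail or retraces its last edge. If the trail enters a vertex $x$ by $a$ and next leaves it by $b$, then $b<a$, and from the opening of $b$ until its closing, all other edges traversed at $x$ lie strictly between $b$ and $a$.
\end{claim}

We call the trail the {\em stack}, and such a pair $(a,b)$ a {\em passage}. By the last assertion, later passages through a vertex are nested inside earlier ones.

We use induction on time. Let $a'$ be the last edge of the stack and $d$ the chip's next exit. Since $a'$ has not been used as an exit, $d\leq a'$. By nesting, $a'$ is the least open edge entering the chip's vertex, so either $d=a'$ or $d$ is new. Also $d$ comes after all earlier exits, so it lies inside every passage through this vertex. If $d=a'$, then at its other end it lies inside the remaining passages, again by nesting.

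It remains to treat a new edge $e$ arriving at a vertex $x$ whose latest passage is $(a,b)$. Since $e$ is new, $e>b$. Suppose that $e>a$. The part of the stack from $b$ through $e$ is a closed trail $\Lambda$, and we write $\Lambda=\partial\psi$. Define the height of an edge to be the smaller value of $\psi$ on its two sides. At every vertex the outgoing edges of $\Lambda$ precede the incoming ones, so the parent edge has the least height there. Let $\mu$ be the least height at $x$. Following parent edges from $x$, we see that the stub has height at most $\mu$.

On the other hand $a$ has height $\mu+1$, because $b<a<e$. Trace the stack backward from $a$. At a passage through a vertex other than $x$, the two edges enclose all the edges of $\Lambda$ at that vertex, so they have equal heights. We therefore arrive, at height $\mu+1$, either at the stub or at an earlier exit $b'<b$ from $x$. But such an exit has height $\mu$. This contradiction proves Claim \ref{stack}.\\

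Let $\ell_t$ be the face to the left of the $t$-th step. Imagine the chip's {\em left hand}, a curve which runs just to the left of each step, beginning with the stub, and passes from one step to the next along a small arc about their common vertex. Away from $v$ both $N$ and $B$ are divergence-free, so net numbers of crossings do not depend on which way the arc goes.

\begin{claim}\label{hand}
Until the chip first visits $v$, the net number of times its left hand has crossed $B$ from right to left equals $h(\ell_t)$, and this is nondecreasing in $t$.
\end{claim}

By (\ref{defh}), it suffices to show that each arc has zero net crossing of $N$ and nonnegative net crossing of $B$ from right to left. Note first that no edge of $B$ is yet closed. Indeed, a vertex sends the chip to its parent only after receiving it from every neighbor, so closing an edge of $B$ requires an earlier visit to $v$.

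Suppose the chip enters $x$ by $e$ and leaves by $d$. If $e$ has just been closed, let the arc go clockwise over the edges strictly between $e$ and $d$. These were used as exits while $e$ was open, so they are closed by Claim \ref{stack}. They belong to neither $N$ nor $B$.

If $e$ has just been opened, let the arc go counterclockwise over the interval of edges $[d,e]$. If $e$ is closed by the time the chip reaches $c$, then so is the whole interval. If not, the edges of $N$ in the interval are those of the passage beginning with $e$ and of the later passages through $x$. Either way the net crossing of $N$ is zero.

This arc crosses the outgoing edge of $B$, if at all, from right to left. It crosses the incoming edge of $B$ only when $e$ is the parent edge of $x$. In that case Claim \ref{stack} shows that the stack has no earlier passage through $x$, so all edges before $d$ are closed. The outgoing edge of $B$ then lies in $[d,e]$, and the two crossings cancel. This proves Claim \ref{hand}.

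\subsection{Orientations}

Given an orientation of a plane graph, charge a dual path $1$ for crossing an edge from left to right and nothing for crossing from right to left. Call the orientation {\em $(v,f)$-good} if every vertex can be reached from $v$ by a directed path and every face can be reached from $f$ at no cost.

A spanning tree $T$ gives a good orientation $O(T,v,f)$: direct the edges of $T$ away from $v$, and direct each other edge so that $f$ lies on the right of its fundamental cycle. We identify an orientation with the flow equal to $\frac12$ on its darts, so that reversing a directed trail means subtracting it.

The next claim is essentially due to Bernardi \cite{B}, and the reversal of cycles used in its proof is that of \cite{Pr,F}.

\begin{claim}\label{bijection}
For any vertex $v$ and face $f$ of a connected plane multigraph, $T\mapsto O(T,v,f)$ is a bijection onto the $(v,f)$-good orientations. A good orientation is determined by its indegrees.
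\end{claim}

Two orientations with the same indegrees differ by some $\partial\psi$. This $\psi$ is nonincreasing along the costless dual paths of one and nondecreasing along those of the other. If both are good, $\psi$ is constant.

Suppose next that $v$ lies on $f$, and take a dart $e$ leaving $v$ with $f$ on its left. The good orientations containing $e$ correspond to those of the graph with $e$ contracted, since a costless path from $f$ never needs to cross $e$. Those containing the reverse of $e$ correspond to those of the graph with $e$ deleted, since a directed path from $v$ never needs that edge. There are none of the first kind if $e$ is a loop, and none of the second if it is a bridge. As $O(T,v,f)$ contains $e$ exactly when $e\in T$, the bijection follows by induction.

Now let $O$ be $(v,f)$-good, let $f_0$ be any face, and let $D(g)$ be the least cost of a dual path from $f_0$ to $g$. On the darts of $O$ we have $\partial D\in\{0,1\}$. Hence
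\begin{equation}\label{flip}
O\longmapsto O-\partial D
\end{equation}
reverses a union of edge-disjoint directed cycles. This preserves indegrees and reachability of vertices, and it makes the cheapest paths from $f_0$ costless. So (\ref{flip}) is an injection from the $(v,f)$-good to the $(v,f_0)$-good orientations. Exchanging $f$ and $f_0$ shows that it is a bijection.

Thus for every choice of roots there are as many good orientations as spanning trees. Finally, changing $v$ alters the indegrees of $O(T,v,f)$ by an amount independent of $T$, so injectivity for a vertex on $f$ gives it for all $v$. This proves Claim \ref{bijection}.

\begin{claim}\label{directed}
Apart from the stub, $N$ is a directed trail in $O(T,v_0,f)$.
\end{claim}

No passage leaves by a parent edge, so the tree edges in $N$ point away from $v_0$. For the other edges we apply Claim \ref{stack} to the rest of the tour, which starts at $c$, with its own stub in $f$, and ends at $c_0$ with the tree $T$. Its final stack $N'$ is the reverse of $N$, stubs aside.

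Let $e\notin T$ be an edge of $N'$, traversed from $x$ to $y$, and let $C$ be its fundamental cycle, directed along $e$. The paths of $T$ from $x$ and from $y$ consist of last exits, all made after the traversal of $e$. So at any passage $(a,b)$ of $N'$ completed before $e$, the edges of $C$ at that vertex lie strictly between $b$ and $a$. Hence $a$ and $b$ are on the same side of $C$. At the passage $(a,e)$ through $x$, the other edge of $C$ lies strictly between $e$ and $a$, which puts $a$ on the left of $C$. Thus the stub, and with it $f$, is on the left of $C$. Reversing the direction gives Claim \ref{directed}.\\

We can now prove Theorem \ref{exact}. From here on $O=O(T,v,f)$, and $D$ is the least cost from $f_0$ in $O$. Ignoring stubs, $O=O(T,v_0,f)-B$, so $O-\partial h=O(T,v_0,f)-N$. By Claim \ref{directed} this is an orientation. Therefore $\partial h\in\{0,1\}$ on the darts of $O$, and
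\begin{equation}\label{hleqD}
h\leq D .
\end{equation}
We show that both sides have mean $V$.

The flow $J=O(T,v,f)-O(T,v,f_0)$ consists of the edges crossed by the path from $f_0$ to $f$ in the dual tree, each directed so as to be crossed from left to right. Kirchhoff's theorem says that the expected path in a uniform spanning tree is the unit current (see \cite{BLPS}), so $\E J=\partial V$. Since (\ref{flip}) is a bijection, $O-\partial D$ has the law of $O(T,v,f_0)$. Hence $\E\,\partial D=\E J$, and $\E D=V$.

For $h$, we compare the chip with a walker who follows the contour of $T$ from $c_0$ to $c$. This walker also turns clockwise through the darts at each vertex, but it moves only along those of $T$ and passes over the others. Let $n(d)$ indicate that the chip has used the dart $d$, and $m(d)$ that the walker has used or passed over it. If $d^+$ is the next dart clockwise from the same vertex, then
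$$
n(d)-n(d^+)={\bf 1}[d\text{ is the final rotor}]-{\bf 1}[d\text{ is the initial rotor}],
$$
and likewise for $m$. In both cases the final rotors are a uniform tree directed toward $v$, together with the dart preceding $c$. So $\E n(d)-\E m(d)$ is a function $u$ of the tail of $d$ alone.

The flow $n(d)-n(-d)$ is $N$. The flow $m(d)-m(-d)$ is $B+J$: the walker passes exactly one dart of a non-tree edge when its fundamental cycle separates $f_0$ from $f$, and that dart has $f_0$ on the left. Thus $\E N-\E B-\partial V$ is, up to sign, the gradient of $u$. It is also divergence-free, so it vanishes. This gives $\E h=V$, and (\ref{hleqD}) forces
\begin{equation}\label{hisD}
h=D\quad\text{for every tree }T.
\end{equation}

As $h$ is nonincreasing along costless paths from $f$, its maximum is $k=h(f)$. For $1\leq j\leq k$ let $A_j=\{g:h(g)<j\}$. This set is connected in the dual by cheapest paths from $f_0$, and its complement is connected by costless paths from $f$. So its boundary is a simple cycle $L_j$, which $O$ directs with $A_j$ on the left. These cycles are edge-disjoint and sum to $\partial h$. Theorem \ref{exact} follows.

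\subsection{Counting Cycles}

Let $g_0=f_0,g_1,\ldots,g_q=f$ be the path in the dual tree of $T$. Let $C_p$ be the fundamental cycle of the edge between $g_{p-1}$ and $g_p$. The interiors of $C_1,\ldots,C_q$ contain $f_0$ and increase with $p$. The next claim replaces the cycles $L_j$ by these more familiar ones.

\begin{claim}\label{palm}
Let $F(C,O)\geq0$ depend only on a cycle $C$ surrounding $f_0$ and on the orientation of the edges strictly outside $C$. Then
$$
\E\sum_{j=1}^kF(L_j,O)\leq\E\sum_{p=1}^qF(C_p,O)\,\big(V(g_p)-V(g_{p-1})\big).
$$
\end{claim}

Given $T$ and $j$, put $C=L_j$ and reverse $L_1,\ldots,L_{j-1}$ in $O$. Every face inside $C$ can now be reached from $f_0$, and every face outside from $f$, at no cost and without crossing $C$. Contracting $C$ and its interior leaves a $(v,f)$-good orientation. Contracting $C$ and its exterior to a vertex $w$ leaves a $(w,f_0)$-good orientation. By Claim \ref{bijection} each comes from a spanning tree of the contracted graph. These two trees and $C$ make up a connected spanning subgraph $U$ of $G$ whose only cycle is $C$.

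From $U$ we recover an orientation with the indegrees of $O$, hence $O$ itself, and hence $j$. So $(T,j)\mapsto U$ is injective. Moreover, for each $e\in C$ the orientation $O(U-e,v,f)$ agrees with $O$ outside $C$.

For any connected spanning subgraph $U$ with a single cycle $C$ surrounding $f_0$, write $F(U)=F(C,O(U-e,v,f))$, which does not depend on $e\in C$. Let $I(e)$ be the current passing outward across $e$. These currents sum to $1$ over $C$, so
$$
\sum_T\sum_jF(L_j,O)\leq\sum_UF(U)=\sum_U\sum_{e\in C}F(U)\,I(e).
$$
The pairs $(U,e)$ correspond, by $T=U-e$, to the pairs $(T,p)$. Dividing by the number of spanning trees proves Claim \ref{palm}.

The weights in Claim \ref{palm} may be negative. We shall only sum them over intervals of $p$, where they telescope.

\subsection{The Square Lattice}

Let $G$ be the square $\{-n+1,\ldots,n\}^2$, let $v=(n,n)$, and let $c$ be its corner in the outer face. For now $c_0$ is any corner within distance $n/2$ of the center, and $z_0$ is the center of $f_0$. All constants are independent of $n$ and $c_0$.

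The {\em scale} of a bounded face $g$ is $s(g)=\lfloor\ln(1+|g|)\rfloor$, where $|g|$ is the distance from $z_0$ to the center of $g$. Let $s(f)$ be one more than the largest of these, and put $\rho=1/(2\pi)$. We need three standard facts.

\medskip\noindent
(G) {\em For every face, $V(g)=\rho\,s(g)+O(1)$.} This is the usual estimate for the Green function of simple random walk \cite[Section 1.6]{L}.

\medskip\noindent
(A) {\em There are exponents $\gamma_m\to\infty$, with $\gamma_2>0$, and constants $K_m$ such that an annulus in the square with radii $1\leq a<b$ is crossed by $m$ disjoint paths of $T$ with probability at most $K_m(a/b)^{\gamma_m}$.} This is due to Aizenman, Burchard, Newman and Wilson \cite{ABNW}.

\medskip\noindent
(M) {\em Conditioning on $T$ outside a subsquare of side $b$ changes the law of $T$ in the concentric disc of radius $a\leq b/8$ by at most $K(a/b)^2$ in total variation.} Indeed, every such conditional law lies stochastically between the wired and free spanning trees of the subsquare \cite[Section 4]{BLPS}. Each of the $O(a^2)$ edges of the disc has probability $\frac12+O(b^{-2})$ under both. For the wired tree this follows from Kirchhoff's formula and the difference estimates for harmonic functions \cite[Section 1.7]{L}, and for the free tree it follows by duality.

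\medskip
For a cycle $C$ surrounding $f_0$, let $\alpha(C)$ be the least scale of a face outside it and $\beta(C)$ the greatest scale of a face inside it. For $0\leq i\leq s(f)$ put
\begin{align*}
H_i&=\min\{h(g):s(g)\geq i\}=\#\{j:\beta(L_j)<i\},\\
H_i^+&=\max\{h(g):s(g)\leq i\}=\#\{j:\alpha(L_j)\leq i\}.
\end{align*}

\begin{claim}\label{moments}
We have $\E(H_i^+-H_i)\leq K$ and $\E H_i=\rho i+O(1)$. For $l<m$,
$$
\Var(H_m-H_l)\leq K(m-l).
$$
\end{claim}

Write $\alpha_p=\alpha(C_p)$ and $\beta_p=\beta(C_p)$; both are nondecreasing in $p$. By (G), and since no edge carries more than unit current,
\begin{equation}\label{telescope}
\sum_{p=p_1}^{p_2}\big(V(g_p)-V(g_{p-1})\big)\leq\rho\,(\beta_{p_2}-\alpha_{p_1})+K .
\end{equation}
Let $Z_i$ be the least $z\geq0$ such that, for all $p$,
$$
\alpha_p\leq i\ \Rightarrow\ \beta_p\leq i+z\qquad\text{and}\qquad\beta_p\geq i\ \Rightarrow\ \alpha_p\geq i-z .
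$$
A cycle which reaches both sides of an annulus crosses it twice, and only one edge of $C_p$ is missing from $T$. So if $C_p$ crosses an annulus, then $T$ has two disjoint crossings of its inner or its outer half, taken on a logarithmic scale. By (A),
\begin{equation}\label{tail}
\Prob(Z_i>z)\leq Ke^{-\gamma z}.
\end{equation}
(Restricting the annuli to the square loses only boundedly many scales.)

Now $H_i^+-H_i$ counts the $L_j$ with $\alpha(L_j)\leq i\leq\beta(L_j)$. The $p$ with $\alpha_p\leq i\leq\beta_p$ form an interval, so Claim \ref{palm} and (\ref{telescope}) give
$$
\E(H_i^+-H_i)\leq2\rho\,\E Z_i+K=O(1).
$$
A fixed face $g$ of scale $i$ has $H_i\leq h(g)\leq H_i^+$. Theorem \ref{exact} and (G) therefore give $\E H_i=\rho i+O(1)$.

We turn to the variance. Put $Y=H_m-H_l$, and let $Y_i=H_{i+1}-H_i$ be the number of $j$ with $\beta(L_j)=i$. If $\beta(C)<m$, let $M(C)$ be the least cost of a dual path which starts at a face sharing an edge with $C$, stays outside $C$, and ends at scale at least $m$. Otherwise let $M(C)=0$. This depends only on $C$ and the orientation outside it.

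The faces just outside $L_j$ have $h=j$, so (\ref{hisD}) gives $M(L_j)=\max(H_m-j,0)$. Hence
$$
\sum_j{\bf 1}[\beta(L_j)\geq l]\,M(L_j)=\binom Y2 .
$$
We apply Claim \ref{palm} to this sum. Cutting a dual path at its last exit from a larger cycle shows that $M(C_p)$ is nonincreasing in $p$. So the right side of Claim \ref{palm} is the expectation of a sum, over $u\geq1$, of telescoping sums over the intervals
$$
\{p:\beta_p\geq l,\ M(C_p)\geq u\}.
$$

Suppose this interval is nonempty, with ends $p_1\leq p_2$. Take a dual path of cost $H_m$ from $f_0$ to a face of scale at least $m$. After its last exit from $C_{p_2}$ it still pays at least $u$. So some face outside $C_{p_2}$ has $h\leq H_m-u$, and lies inside $L_j$ for $j=H_m-u+1$. With $i=\beta(L_j)$ we obtain
$$
l-Z_l\leq\alpha_{p_1}\leq\alpha_{p_2}\leq i<m,\qquad\beta_{p_2}\leq i+Z_i .
$$
Different $u$ give different $j$. By (\ref{telescope}),
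$$
\E\binom Y2\leq\sum_{i<m}\E\Big[Y_i\,{\bf 1}[i\geq l-Z_l]\,\big(\rho(i-l+Z_i+Z_l)+K\big)\Big].
$$

Let $Q=\max_i(\E Y_i^2)^{1/2}$, which is finite because $G$ is. By Cauchy--Schwarz and (\ref{tail}), a term with $i<l$ is at most $KQe^{-\gamma(l-i)}$, and a term with $i\geq l$ is at most $\rho(i-l)\E Y_i+KQ$. Thus
\begin{equation}\label{bootstrap}
\E\binom Y2\leq\rho\sum_{i=l}^{m-1}(i-l)\,\E Y_i+KQ\,(m-l).
\end{equation}
Taking $m=l+1$ gives $\E Y_l^2\leq KQ$ for every $l$. So $Q^2\leq KQ$, and $Q$ is bounded. For general $m$, the sum in (\ref{bootstrap}) equals
$$
\sum_{i=l+1}^{m-1}\E(H_m-H_i)=\frac{\rho}{2}(m-l)^2+O(m-l).
$$
Therefore $\E Y^2\leq\rho^2(m-l)^2+K(m-l)$. As $\E Y=\rho(m-l)+O(1)$, Claim \ref{moments} is proved.\\

It remains to control the winding of $B$. Estimates of this kind for loop-erased walk go back to \cite{K,S}; we prove the form that we need. Take $v_0=(0,0)$ and $z_0=(\frac12,\frac12)$, and continue $B$ from $v$ to infinity along the diagonal. Let $\theta$ be a continuous branch of $\arg(z-z_0)$ on the complement of this curve.

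Let $\theta_i$ be the average of $\theta$ over the circle $|z-z_0|=e^i$, and let $\omega_i$ be the oscillation of $\theta$ over the annulus $e^{i-2}\leq|z-z_0|\leq e^{i+3}$. We consider only $0\leq i\leq\ln n-10$.

\begin{claim}\label{tree}
We have $\E\omega_i^4\leq K$. For $l<m$, the difference $\theta_m-\theta_l$ has mean zero and variance at most $K(m-l)$.
\end{claim}

Join two points of the annulus by a radial segment and a circular arc. Along this route $\theta$ changes by at most $\pi$, apart from jumps of $2\pi$ where the route crosses $B$. At each jump, the continuous argument along $B$ equals one of the two limiting values of $\theta$. So $B$ has at least $\gamma\omega_i-K$ points in the annulus whose arguments differ pairwise by more than $2\pi$. Between successive points it makes a full turn about $z_0$. Hence $T$ has at least $\gamma\omega_i-K$ disjoint paths of diameter at least $e^{i-3}$ starting in the disc of radius $e^{i+4}$.

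Suppose there are $y$ such paths. Fix a large integer $m_0$ and cover the disc by at most $y/m_0$ discs of radius $O(e^iy^{-1/2})$. Then $m_0$ paths start in the same small disc. By (A) this has probability $O(y^{1-\gamma_{m_0}/2})$, which bounds the fourth moment.

Let $W_i=\theta_{i+1}-\theta_i$, so that $|W_i|\leq\omega_i$. Reflection in the diagonal shows that $\E W_i=0$. Also, $W_i$ is determined by the darts of $B$ meeting the annulus with radii $e^i$ and $e^{i+1}$.

Let $j-i$ be large and put $u=(j-i)/10$. Consider the two annuli between the radii $e^{i+2}$, $e^{i+u}$ and $e^{i+2u}$. Except with probability $Ke^{-\gamma u}$, neither has two disjoint crossings. In that case any path of $T$ from $v_0$ to radius $e^{i+2u}$ meets $B$ in the second annulus and agrees with $B$ up to that point, and neither path returns afterward to radius $e^{i+2}$. So, by the fourth moment bound, $W_i$ is within $Ke^{-\gamma u}$ in $L^2$ of a function of the edges inside radius $e^{i+2u}+1$, itself bounded by $\omega_i$.

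In the same way, using paths from $v$, we approximate $W_j$ by a function of the edges outside radius $e^{j-2u}-1$. By (M) and the fourth moment bounds, $|\E W_iW_j|\leq Ke^{-\gamma(j-i)}$. Summing proves Claim \ref{tree}.\\

We now finish the proof of Theorem \ref{main}. As $n\to\infty$ the tree $T$ converges in law to the uniform spanning tree of $\Z^2$, which is connected \cite{P}. So the law of any fixed number of steps converges. Since no dart is repeated, $\tau_R\leq KR^2$. It is therefore enough to obtain bounds for all large $n$. Put $l=\lfloor\ln r\rfloor$ and $m=\lfloor\ln R\rfloor$.

The chip and its left hand wind about $z_0$ by the same amount up to a constant, and $\theta$ drops by $2\pi$ whenever $B$ is crossed from right to left. By Claim \ref{hand}, with $g=\ell_{\tau_r}$ and $g'=\ell_{\tau_R}$,
$$
\Theta(\tau_R)-\Theta(\tau_r)=2\pi\big(h(g')-h(g)\big)+\theta(g')-\theta(g)+O(1),
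$$
where $\theta$ is evaluated at the centers of the faces. We have $H_l\leq h(g)\leq H^+_{l+2}$ and $|\theta(g)-\theta_l|\leq\omega_l$, and similarly for $g'$. Hence
$$
\Delta=2\pi\big(H_m-H_l-\rho(m-l)\big)+(\theta_m-\theta_l)+\xi,\qquad\E|\xi|\leq K .
$$
Claims \ref{moments} and \ref{tree} give (i).

For (ii), suppose the chip returns within distance $r$ of $z_0$ after time $\tau_R$ and before visiting $v$. Since $h(\ell_t)$ is nondecreasing, $H_m\leq H^+_{l+2}$. Then either $H_m-H_l\leq\rho(m-l)/2$ or $H_{l+2}^+-H_l\geq\rho(m-l)/2$. By Claim \ref{moments} and the inequalities of Chebyshev and Markov, this has probability at most $K/\ln(R/r)$. Part (ii) follows. Note that the argument applies to every starting corner within distance $n/2$ of the center.

For (iii), let $\mu\geq10$ and $r=\mu\sqrt t$, and let $S$ be the disc of radius $r$ about the center. Consider the chip as it leaves each corner in $S$ during one tour. Call the corner {\em fast} if the chip reaches distance $(\mu+1)r$ from it within $t$ steps. Call it {\em returning} if, before next visiting $v$, the chip reaches that distance and then comes back to $S$. The tree seen at each corner is uniform, so each is returning with probability at most $K/\ln\mu$.

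A fast corner which is not returning is occupied at most $t$ steps before the last visit to $S$ that precedes a visit to $v$. The tour visits $v$ twice, so there are at most $2(t+1)$ such corners, out of at least $\gamma r^2$. As $n\to\infty$, every corner in $S$ has the same limiting probability of being fast. Therefore
$$
\Prob\Big(\max_{s\leq t}|X_s|\geq\mu(\mu+1)\sqrt t\Big)\leq\frac K{\ln\mu}+\frac K{\mu^2},
$$
which gives the upper bound in (iii). For the lower bound, the chip has reached distance $\gamma\sqrt t$ by time $t$, and we apply (ii) with $r=1+\sqrt t/\lambda$. This completes the proof of Theorem \ref{main}. \qed

\medskip
To deduce Corollary \ref{nosle}, let $\eta$ be a scaling limit, and couple the paths so that they converge almost surely. By (ii), $\eta$ does not return to the origin after leaving it. For all radii $a<b$ outside a countable set, the times at which the paths first reach these radii converge. Hence so does the angle swept between those times. By (i) and Fatou's lemma, the limiting angle $\Phi$ satisfies
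$$
\E|\Phi-\ln(b/a)|\leq K\sqrt{\ln(b/a)}\qquad(b\geq2a).
$$
If the law of $\eta$ were invariant under a reflection, $\Phi$ would be symmetric and the left side would be at least $\ln(b/a)$. This is impossible for large $b/a$. \qed

\section{Conjectures}

Theorem \ref{main} fixes the scaling of time and removes the expected candidate for the limit. We believe that a limit exists nevertheless.

\begin{conjecture}\label{limit}
As $\delta\to0$, the paths $t\mapsto\delta X_{t/\delta^2}$ converge in law to a continuous space-filling curve.
\end{conjecture}

The bound in (iii) controls a typical interval of time. It is too weak to exclude exceptional intervals in which the chip moves very quickly, so tightness in the uniform topology is part of the conjecture.

The limit should also depend on the lattice. On the hexagonal, square and triangular lattices, of degree $q=3,4,6$, the voltage in the dual lattice grows like $\frac1{2\pi}\cot(\pi/q)\ln|g|$. By Theorem \ref{exact}, the cycles $L_j$ then contribute on average $1/\sqrt3$, $1$ and $\sqrt3$ radians for each factor of $e$ in distance. The rest of the proof uses the lattice only through its symmetries and the facts (G), (A) and (M), which we have quoted for $\Z^2$ alone.

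\begin{conjecture}
The stationary rotor walks on periodic plane graphs, embedded so that simple random walk is isotropic, converge to a one-parameter family of curves, up to a linear change of time. The parameter is the mean rate of winding.
\end{conjecture}

Finally, we expect the bound on fluctuations in (i) to have the correct order.

\begin{conjecture}
As $R\to\infty$, the ratio $(\Theta(\tau_R)-\ln R)/\sqrt{\ln R}$ converges in law to a nondegenerate centered normal variable.
\end{conjecture}

\section{Acknowledgements}

Several ideas used here belong to others. The reversal of cycles by planar rotor walks was found in \cite{PPS} and developed in \cite{HLMPPW,CCG}. Baker and Wang \cite{BW} proved that, on a plane graph, rotor-routing and Bernardi's bijection define the same action of the sandpile group; our identity (\ref{hisD}) is an analogue of their theorem for the flow of the chip. Comparing rotors with a linear process through their initial and final states is in the spirit of \cite{CS}. Spirals of a different, Archimedean kind were observed in simulations of rotor walks in \cite{PPP}.

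\end{document}
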